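# Energy dissipation in two-dimensional Euler flows with $L^p$ vorticity, for every $p<3/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p<3/2$ we construct a weak solution of the unforced Euler equations on $\mathbb T^2$ with vorticity in $C_tL^p_x$ and strictly decreasing kinetic energy. This proves the energy conjecture of Bruè, Colombo and Kumar, and the range of $p$ is sharp. The solutions are renormalized, satisfy the local energy inequality, and dissipate at a single point. They consist of infinitely many nested vortex patches, whose boundary waves carry energy to the centre through a chain of exact resonances.

## 1. Introduction

Consider
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla P=0,\qquad \operatorname{div}u=0$$
on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Write $\omega=\operatorname{curl}u$ and $E(t)=\frac12\int|u|^2$.

**Known results.** Energy is conserved if $\omega\in L^\infty_tL^{3/2}_x$ [CCFS, CLNS]. For solutions of the vorticity equation, Huysmans [H] recently weakened this condition to $L^{3/2}_{t,x}$. Vanishing viscosity solutions with $L^p$ vorticity conserve energy for every $p>1$ [CLNS].

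Bruè, Colombo and Kumar [BCK, Conjecture 1.4] conjectured that for every $p<3/2$ there are non-conservative weak solutions with $\omega\in L^\infty_tL^p_x$. They proved this for $p=1+1/6500$ by convex integration. To my knowledge this is still the best exponent; see the account in [H]. The recent nonunique solutions with $L^p$ vorticity for large $p$ [Ch, Co, HQSZ] lie in the conservative range.

**Theorem.** *Let $1\le p<3/2$. There is a weak solution $u\in C([0,1];L^3(\mathbb T^2))$ with $\omega\in C([0,1];L^p(\mathbb T^2))$ such that:*

1. *$E\in C^1([0,1])$ and $E'(t)<0$ for every $t$.*
2. *In distributions,*
$$\partial_t\tfrac{|u|^2}2+\operatorname{div}\Big(\big(\tfrac{|u|^2}2+P\big)u\Big)=E'(t)\,\delta_{x=0}.$$
3. *$u\omega\in L^\infty_tL^1_x$, and $\partial_t\omega+\operatorname{div}(u\omega)=0$ holds in both the distributional and the renormalized sense.*

Thus $3/2$ is the exact threshold, even among solutions that transport their vorticity.

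By Sobolev embedding, for any given $\beta<1/3$ and $s<2/3$ we may take $u\in C_t(B^\beta_{3,\infty}\cap H^s)$. This gives a two-dimensional counterpart of the $L^3$-based strong Onsager theorem of [GKN]. Viewed on $\mathbb T^3$, the solutions also exceed the regularity $C_tH^s$, $s<1/2$, of the non-conservative flows in [BMNV, NV]. The solution depends on $p$, and no density statement is claimed.

**Mechanism.** The radial vortex $\sum_n\Lambda^n1_{\{|x|<\rho^n\}}$ carries Kelvin waves whose frequency on the $n$-th circle is proportional to $\Lambda^n$. If $\Lambda$ is the golden ratio, these waves are in exact resonance:
$$2\Lambda^n=\Lambda^{n+1}+\Lambda^{n-2}.$$
The natural size of the energy flux at level $n$ is $(\Lambda^3\rho^4)^n$, and the vorticity lies in $L^p$ if $\Lambda^p\rho^2<1$. Precisely when $p<3/2$, we can also have $\Lambda^3\rho^4>1$. A constant flux can then be carried by waves of geometrically decreasing relative amplitude, so a normal form of finite order suffices. We show that the constant-flux state of the normal form is hyperbolic, and find an exact solution near it.

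Several ideas have precedents. Resonant chains appear in [CKSTT], and constant-flux states in dyadic models [CFP]. Spatially decaying normal forms go back to [FSW]. Straightening the transport along a contour is used in KAM theory for patches [BHM]. The analytic norms follow [DR1].

## 2. The contour equations

### Parameters and norms

We may assume $p>4/3$. Let $\Lambda=(1+\sqrt5)/2$. Fix a nondegenerate compact interval
$$I\subset\big(\Lambda^{-3/4},\min\{0.7,\Lambda^{-p/2}\}\big).$$
For $\rho\in I$ put
$$\alpha=\Lambda\rho^2<0.8,\qquad w=\Lambda\rho^4,\qquad \gamma=(\Lambda^3\rho^4)^{-1/5}\in(0.99,1),$$
$$G=\sum_{l\ge1}\alpha^l,\qquad G'=\sum_{l\ge1}(\alpha\gamma^2)^l,\qquad \Omega=\tfrac12(1+\Lambda+G).$$

Fix an integer $M\ge6$ with $\gamma^M\le\Lambda^{-2}$ on $I$. We will then choose, in order, a large $m\in4\mathbb N$, a value $\rho\in I$, a small $\epsilon$, and a small time $T$. Unless stated otherwise, constants may depend on $M,m,\rho$ but not on $\epsilon,T$.

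For a *level* $n\in\mathbb Z$ set $\epsilon_n=\epsilon\gamma^{n_+}$ and $\delta_n=\Lambda^{-n_+}$, where $n_+=\max(n,0)$. We will use
$$\epsilon_n^M\le\delta_n^2,\qquad \Lambda^n\sum_{d\ge0}(1+d)^C\Lambda^{-rd}\delta_{n-d}^2\lesssim\delta_n\quad(r>2).\tag{1}$$
On sequences, let $(Sh)_n=h_{n+1}$ and $(Dh)_n=\Lambda^nh_n$. Thus $SD=\Lambda DS$.

The unknown functions of the angle $\theta$ are $\pi/2$-periodic, so wave numbers $k$ lie in $4\mathbb Z$. The angular mean is $\langle\cdot\rangle$. Let $\mathcal B^j$ be the Banach algebra with norm
$$\|f\|_j=\sum_k(1+|k|)^j\sup_{0\le t\le T}e^{\sigma(t)|k|}|\hat f(t,k)|,\qquad\sigma(t)=1-\frac t{2T}.$$
For sequences of functions put $\|h\|_{Y^j}=\sup_n\delta_n^{-1}\|h_n\|_j$.

### The patches

We seek
$$\omega=\sum_{n\ge0}\Lambda^n1_{\Sigma_n(t)}-\text{const},\qquad \Sigma_n=\{re^{i\theta}:r<\rho^nR_n(\theta)\},\qquad R_n=\sqrt{1+2\xi_n},\tag{2}$$
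with all $\xi_n$ uniformly small. The means $s_n=\langle\xi_n\rangle$ fix the areas. We take $s_n=c_*\epsilon_n^2$ for $n\ge0$, with $c_*$ chosen in Section 6, and $s_n=0$ for $n<0$.

Let $\psi=\Delta^{-1}\omega$, $u=\nabla^\perp\psi$, and $\Psi_n^{\mathbb T}=\rho^{-2n}\psi(\rho^nR_ne^{i\theta})$. The patches move with the fluid exactly when
$$\partial_t\xi_n+\partial_\theta\Psi^{\mathbb T}_n=0\qquad(n\ge0).\tag{3}$$

We compare (3) with a scale-invariant model having a contour for every $n\in\mathbb Z$. Modulo constants, define $\Psi_n=\Lambda^n\sum_{l\in\mathbb Z}\Psi_n^{(l)}$ by
$$\Psi^{(0)}_n=\Psi^{\rm self}(\xi_n)+\frac\Lambda2\xi_n+\frac{G+2G's_n}4\log(1+2\xi_n),$$
$$\Psi_n^{(l)}=-\alpha^l\sum_{k\ne0}\frac{\rho^{|kl|}}{2|k|(2\pm|k|)}R_n^{\mp|k|}e^{ik\theta}\big\langle R_{n+l}^{2\pm|k|}e^{-ik\theta}\big\rangle,\qquad\pm=\operatorname{sgn}l,\quad l\neq 0.\tag{4}$$
Here $\Psi^{\rm self}(\xi)$ is the planar Newtonian potential of $\{r<\sqrt{1+2\xi}\}$, restricted to its boundary. These formulas come from the Fourier expansion of $\log|x-y|$. The last two terms of $\Psi_n^{(0)}$ are the radial fields of the outer and inner patches.

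We will reparametrize the contours by $\varphi_n=\theta+\beta_n(\theta)$, writing $z_n=\rho^n(R_n\circ\varphi_n)e^{i\varphi_n}$. Let $V_n$ be the angular velocity of the model flow on contour $n$. A variation $h_n/\varphi_n'$ of $\xi_n\circ\varphi_n$, with $\langle h_n\rangle=0$, adds the area element $\rho^{2n}h_n\,d\theta$. The first variation of $\Psi_n\circ\varphi_n$ is therefore, modulo constants,
$$\frac{V_n\circ\varphi_n}{\varphi_n'}h_n+(\mathcal Kh)_n,\qquad (\mathcal Kh)_n=\Lambda^n\sum_l\alpha^l\big\langle\log|z_n(\theta)-z_{n+l}(\cdot)|\,h_{n+l}\big\rangle.\tag{5}$$
The operator $\mathcal K$ is symmetric for the pairing $\sum_nw^n\langle h_n\tilde h_n\rangle$.

**Lemma 1.**

(a) *Regard the $l$-th summands of $\Lambda^{-n}\partial_\theta(\Psi_n\circ\varphi_n)$, $\Lambda^{-n}V_n\circ\varphi_n$ and $\Lambda^{-n}\mathcal K$ as functions of $(\xi\circ\varphi,\beta,s)$ at levels $n$ and $n+l$. They are holomorphic on a fixed ball of $\mathcal B^{j+1}$. The first two take values in $\mathcal B^j$, and the third in the operators on its mean-zero subspace. All are bounded by $C\Lambda^{-2.4|l|}$. On $2\pi/m$-periodic functions the bound is $C\Lambda^{-m|l|/2}$.*

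(b) *For $n\ge0$ we have $\Psi_n^{\mathbb T}=\Psi_n-c_0\xi_n+\mathcal R_n$. Here $c_0$ is a constant, and $\|\partial_\theta(\mathcal R_n\circ\varphi_n)\|_0\le C\delta_n$ on a fixed ball of $\mathcal B^1$.*

*Proof.* (a) For $l\ne0$, use (4) and change variables in the mean. On a small ball, the powers of $R$ and the factors $e^{ik\beta}$ cost at most $(1+\eta)^{|k|}$, with $\eta$ small. The sums converge geometrically. Their size is set by the lowest wave number, and $\rho^4/\alpha<\Lambda^{-2.4}$.

For the self-interaction, in complex notation,
$$\nabla\psi(z(\theta))=\frac i{2\pi}\int_0^{2\pi}\log|z(\theta)-z(\theta+\eta)|\,z'(\theta+\eta)\,d\eta.$$
The quotient
$$\frac{z(\theta)-z(\theta+\eta)}{e^{i\theta}-e^{i(\theta+\eta)}}\tag{6}$$
differs from $1$ in $\mathcal B^j$ by at most $C\|z-e^{i\theta}\|_{j+1}$, uniformly in $\eta$. Expand its logarithm and that of its conjugate. The remaining kernel $\log|1-e^{i\eta}|$ is integrable. The same expansion treats $\mathcal K$.

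(b) On $|x|<2\pi$, the periodic Green function is the sum of $\frac1{2\pi}\log|x|$, a multiple of $|x|^2$, and a harmonic function with fourfold symmetry. The quadratic term contributes to $c_0$. The harmonic term adds $\operatorname{Re}\sum_{k\ge4}c_kz^k$ to $\psi$, with $|c_k|\le C4^{-k}$. It therefore contributes $O(\rho^{2n})$ to $\mathcal R_n$.

The fictitious contours at negative levels contribute a constant multiple of $\xi_n$, together with $\Lambda^n\sum_{l<-n}\Psi^{(l)}_n=O(\Lambda^{-1.4n})$. ∎

A uniformly rotating frame removes $c_0$. It remains to solve
$$\partial_t\xi_n+\partial_\theta(\Psi_n+\mathcal R_n)=0\qquad(n\ge0).\tag{7}$$
Now $\mathcal R$ also depends on time, with the same bound. We may choose the small functions $\xi_n$, $n<0$, freely, since they cancel from (7).

## 3. Linear waves and divisors

For $k>0$, linearizing the model at $\xi=0$, $s=0$ gives $\partial_t\hat\xi(k)=-iDL_k(S)\hat\xi(k)$, where
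$$L_k(z)=\ell_k-\frac12\sum_{l\ne0}\alpha^l\rho^{k|l|}z^l,\qquad \ell_k=k\Omega-\frac12.$$
Use the algebra of Laurent series with norm $\sum|c_l|\Lambda^{2.1|l|}$. Since $k\ge4$ and $\rho\le0.7$, we have $\|L_k-\ell_k\|<3.1$ and $\ell_k>4.7$. We may therefore define
$$\log L_k=\log\nu_k+\sum_{l\ne0}p_{k,l}z^l,\qquad g_k(z)=\exp\sum_{l\ne0}\frac{p_{k,l}}{\Lambda^l-1}z^l.$$
Then $L_k(z)g_k(z)=\nu_kg_k(\Lambda z)$, which means
$$DL_k(S)g_k(S)=g_k(S)\,\nu_kD.$$
Put $\nu_{-k}=-\nu_k$, and let $\mathcal G$ act as $g_{|k|}(S)$ on wave number $k$. It diagonalizes the linear equation, with frequencies $\nu_k\Lambda^n$. It has three further properties.

- The series $g_k(z)^{\pm1}-1$ and $g_k(\Lambda z)^{\pm1}-1$ have norms exponentially small in $k$. For $k\in m\mathbb N$, this also holds with weight $\Lambda^{m|l|/2}$.
- $\mathcal G$ is unitary for the weights $w^n$. Indeed, $\alpha^{-l}p_{k,l}$ is even in $l$, which gives $g_k(z)g_k(1/(wz))=1$.
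- The compression of $\mathcal G$ to levels $n\ge0$ is invertible on $Y^j$. To see this, split the exponent into positive and negative powers. The compression is then a product of two invertible triangular operators (Wiener–Hopf factorization).

Call the wave numbers $\pm m$ *active* and all other nonzero wave numbers *passive*. Write $\nu=\nu_m$.

**Lemma 2.** *Let $\mathsf x$ be a sum of at most $M+1$ terms $\pm\Lambda^{n_i}$. Let $d$ be one plus the diameter of the set of levels appearing in the expression considered.*

(a) *If $\mathsf x\ne0$, then $|\mathsf x|\ge c\Lambda^{\min n_i}$.*

(b) *For almost every $\rho\in I$ there are $c,C>0$ with the following properties. For $0<|k|\le(M+1)m$,*
$$|\nu\mathsf x-k\Omega\Lambda^n|\ge c\Lambda^nd^{-C},\qquad |\nu\mathsf x-\nu_k\Lambda^n|\ge c\Lambda^nd^{-C},\tag{8}$$
*where $k$ is passive in the second inequality. For passive $k,k'$ with $|k-k'|\le Mm$ and $(n,k)\ne(n',k')$,*
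$$|\nu\mathsf x+\nu_{k'}\Lambda^{n'}-\nu_k\Lambda^n|\ge c\,(|\mathsf x|+\Lambda^n+\Lambda^{n'})(d+|k|)^{-C}.\tag{9}$$

*Proof.* (a) The number $\mathsf x\Lambda^{-\min n_i}$ is a nonzero element of $\mathbb Z[\Lambda]$. Its Galois conjugate has modulus at most $M+1$, and the product of the two is a nonzero integer.

(b) The functions $\Omega$ and $\nu_k$ are analytic in $\rho\in[0,0.7]$. At $\rho=0$, the function $\Omega-\Omega(0)$ vanishes to order two, while
$$\nu_k-\ell_k=-\frac{\rho^{2k}}{4\ell_k}+O(\rho^{4k}).$$
Hence $1,\Omega,\nu_4,\nu_8,\dots$ are linearly independent.

Take finitely many of these functions. By analyticity and compactness, there is $r\ge1$ such that every combination $f$ with a unit coefficient vector satisfies $\max_{j\le r}|f^{(j)}|\ge c$ throughout $I$. Divide $I$ into boundedly many intervals, on each of which one derivative is bounded below. The elementary sublevel estimate then gives
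$$|\{\rho\in I:|f|\le\eta\}|\le C\eta^{1/r}.\tag{10}$$
This estimate is stable under small $C^{r+1}$ perturbations.

For large $|k|$, the divisor in (9) is a combination of $\nu,\Omega,1$ with coefficients
$$\mathsf x,\qquad k'\Lambda^{n'}-k\Lambda^n,\qquad \mp\tfrac12(\Lambda^{n'}-\Lambda^n),$$
plus an error $o(\Lambda^n+\Lambda^{n'})$ in $C^{r+1}$. This coefficient vector has size at least $c(|\mathsf x|+\Lambda^n+\Lambda^{n'})$.

For the remaining $k$, and for (8), use the exact expansion in $\Omega$ and finitely many $\nu_k$. Its coefficient vector has the corresponding lower bound.

Thus (10) holds uniformly for all normalized divisors. Up to shifts of the levels, only polynomially many have $d+|k|\le L$. The Borel–Cantelli lemma completes the proof. ∎

## 4. Two normal forms

### Local series

We use power series in $a_n,\bar a_n,s_n$, $n\in\mathbb Z$. Assign to these variables, respectively:

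- degrees $1,1,2$;
- wave numbers $m,-m,0$;
- frequencies $\nu\Lambda^n,-\nu\Lambda^n,0$.

These quantities add under multiplication. Write $k(\mathfrak m)$ and $\operatorname{fr}(\mathfrak m)$ for the wave number and frequency of a monomial $\mathfrak m$. Call $\mathfrak m$ *resonant* if $\operatorname{fr}(\mathfrak m)=0$.

Put $\partial_e=\sum(e_n\partial_{a_n}+\bar e_n\partial_{\bar a_n})$, and let $\partial_0$ denote this derivative for $e=-i\nu Da$. Thus $\partial_0\mathfrak m=-i\operatorname{fr}(\mathfrak m)\mathfrak m$. All constructions respect rotations and shifts of the levels. In particular, a function-valued coefficient of $\mathfrak m$ is a multiple of $e^{ik(\mathfrak m)\theta}$.

A family $F_n$ is *local of rate $r$* if, in each degree used, the coefficient of $\mathfrak m$ in $F_n$ is $O(\Lambda^{-r\,\mathrm{diam}})$. Here diam is the diameter of the set consisting of $n$ and the levels in $\mathfrak m$.

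Diameter is subadditive on intersecting sets. Products, substitutions, and multiplication of coefficients by powers of diam therefore cost an arbitrarily small amount of rate. Multiplication by $\Lambda^{\rm diam}$ costs one unit.

Call a family *strongly local* if its rate is at least $m/2-C(M)$. The number of operations below depends only on $M$, so we can choose $m$ such that all these rates exceed $10M$. On the domain
$$|a_n|\le2\epsilon_n,\qquad |s_n|\le C\epsilon_n^2,\tag{11}$$
the degree $j$ part of a strongly local family is $O(\epsilon_n^j)$.

We also need Taylor remainders. Substitute strongly local polynomials without constant term for $\xi,\beta$ in Lemma 1(a). Replace $(a,\bar a,s)$ by $(za,z\bar a,z^2s)$, and apply Cauchy's estimate on $|z|\le c/\epsilon_{n-|l|}$. This gives:

**(R)** The part of degree greater than $M$ in the $l$-th summand gains a factor $C\epsilon_{n-|l|}^M$.

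### The active waves

**Lemma 3.** *There are polynomials $\Phi,\beta,X,\varpi$ of degree at most $M$ with the following properties.*

- *$\Phi_n(\theta)$, $\beta_n(\theta)$ and the scalars $\varpi_n$ are real.*
- *$\Phi$, $\beta$, $D^{-1}X$ and $D^{-1}\varpi$ are strongly local.*
- *$\langle\Phi_n\rangle=s_n$, $\beta$ has no constant term, and the lowest terms of the others are*
$$\Phi_n^{(1)}=2\operatorname{Re}\big((g_m(S)a)_ne^{im\theta}\big),\qquad X^{(1)}=-i\nu Da,\qquad\varpi_n^{(0)}=\Omega\Lambda^n.$$
- *Every monomial of $X_n$ has the wave number and frequency of $a_n$, and a purely imaginary coefficient.*
- *Through degree $M$,*
$$\partial_X\Phi+\partial_\theta\Psi(\Phi)=0,\qquad \partial_0\beta_n+\varpi_n\varphi_n'=V_n(\Phi)\circ\varphi_n.\tag{12}$$

*On (11), the errors in (12) are $O(\delta_n)$ in every $\mathcal B^j$.*

*Proof.* Proceed by degree. In the first equation, the known terms have zero mean and are $D$ times a strongly local family. Apply $\mathcal G^{-1}$. The unknown coefficient of $\mathfrak m$ in mode $(n,k)$ of $\mathcal G^{-1}\Phi$ is then multiplied by $i(\nu_k\Lambda^n-\operatorname{fr}(\mathfrak m))$.

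If $k$ is active and this number vanishes, put the term into $X$. Otherwise divide by it. By Lemma 2(a) and (8), division preserves strong locality. Reflection symmetry makes the Fourier–Taylor coefficients of $\Psi$ real. By induction, those of $\Phi$ are real and those of $X$ are imaginary.

In degree $j$, the unknown part of the second equation is
$$(\partial_0+\Omega\Lambda^n\partial_\theta)\beta_n^{(j)}+\varpi_n^{(j)}.$$
Put the mean into $\varpi_n^{(j)}$, and use the first inequality of (8) for the rest.

By (R) and the $m$-fold symmetric bound in Lemma 1, the errors are $O(\Lambda^n\epsilon_n^M)=O(\delta_n)$. ∎

### The passive waves

Let $\mathcal L=-\partial_\theta(\varpi+\mathcal K)$, with $\mathcal K$ evaluated on the contours given by $\Phi$ and $\beta$.

**Lemma 4.** *There are a real operator-valued polynomial $U$ and real polynomials $\lambda_{n,k}=-\lambda_{n,-k}=O(\Lambda^n|k|)$ with the following properties on (11). If $b$ has only passive modes, then*
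$$\|(\mathcal LU-\partial_0U-iU\lambda)b\|_{Y^0}\le C\|b\|_{Y^1},\tag{13}$$
*where $\lambda$ acts diagonally. As operators on $Y^0$ and $Y^1$,*
$$U=\mathcal G+O(\epsilon),\qquad \partial_eU=O(\sup|e_n|).$$

*Proof.* Consider operator series whose entry from $(n',k')$ to $(n,k)$ at $\mathfrak m$ vanishes unless $k-k'=k(\mathfrak m)$. Let $\mathfrak A$ consist of those whose entries are
$$O_J\big(|k|^{-J}\Lambda^{-r\,\mathrm{diam}}\big)$$
for some $r>2$ and every $J$. The diameter now includes $n'$. On the invariant subspace $k\in m\mathbb Z$ we require a strongly local rate. Put
$$\mathfrak A'=\{\chi\in\mathfrak A:\ D^{-1}\chi D\in\mathfrak A,\ D^{-1}\partial_0\chi\in\mathfrak A\}.$$
Both classes are algebras, and $D\mathfrak A$ is a two-sided $\mathfrak A'$-module. By Section 3, $\mathcal G^{\pm1}-\mathrm{Id}\in\mathfrak A'$.

The terms of positive degree in $\partial_\theta\mathcal K$ belong to $D\mathfrak A$. For $l\ne0$, this follows from the geometric factors in the expansion of the logarithm. For $l=0$, the Taylor coefficients of the logarithm of (6) are trigonometric polynomials of bounded degree in both angles. Consequently
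$$\mathcal G^{-1}\mathcal L\mathcal G=-i\operatorname{diag}(\nu_k\Lambda^n)-(\varpi-\Omega D)\partial_\theta+\mathcal A,\tag{14}$$
where $\mathcal A\in D\mathfrak A$ has no constant term. Since $\mathcal K$ is symmetric and $\mathcal G$ is unitary, (14) is skew for the diagonal Hermitian form
$$\sum_{n,k}\frac{w^n}k|\hat h_n(k)|^2.$$

We now remove, degree by degree, all off-diagonal entries having at least one passive index. If $\chi$ is homogeneous of degree $j$, the substitution $e^\chi$ changes an operator $\mathcal L_1$ into $e^{-\chi}(\mathcal L_1e^\chi-\partial_0e^\chi)$. In degree $j$, this adds the entries of $\chi$ multiplied by
$$i\big(\operatorname{fr}(\mathfrak m)+\nu_{k'}\Lambda^{n'}-\nu_k\Lambda^n\big).$$
Choose $\chi$ to cancel the unwanted entries.

We check that $\chi\in\mathfrak A'$. When $k\notin m\mathbb Z$, both indices are passive. The three terms $\Lambda^n,\Lambda^{n'},|\mathsf x|$ in (9) then give the bounds for $\chi$, $D^{-1}\chi D$ and $D^{-1}\partial_0\chi$, respectively. When $k\in m\mathbb Z$, use (8) or (9), and absorb factors $\Lambda^{\rm diam}$ by strong locality.

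It follows that the form (14) is preserved. The equation for $\chi$ commutes with complex conjugation and with taking adjoints. Hence $\chi$ is real and skew, and so is the transformed operator.

After $M$ steps, the passive columns contain only diagonal entries through degree $M$. Skewness makes these entries imaginary; call them $i\lambda_{n,k}$. Let $U$ be the Taylor polynomial of degree $M$ of $\mathcal Ge^{\chi_1}\cdots e^{\chi_M}$.

The error in (13) consists of finitely many terms of $D\mathfrak A$ of degree greater than $M$, and the Taylor remainder of $\partial_\theta\mathcal K$ applied to $Ub$. Using (R), its size at level $n$ is at most
$$C\Lambda^n\sum_{d\ge0}(1+d)^C\Lambda^{-rd}\epsilon_{n-d}^M\,\delta_{n-d}\,\|b\|_{Y^1}.$$
Now (1) proves (13). The other bounds follow by summing the entries. ∎

## 5. The cubic coefficients

The field $X$ has only odd degrees. We need its cubic part.

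**Lemma 5.** *For all large $m$, there is a set of $\rho\in I$ of positive measure on which*
$$\begin{aligned}X_n^{(3)}=-i\Lambda^n\Big[&a_n\sum_l\big(\kappa_l|a_{n+l}|^2+\kappa_l's_{n+l}\big)\\&+\tau\big(a_{n-1}^2\bar a_{n-3}+2\alpha^2a_{n+1}\bar a_na_{n-2}+\alpha^6\bar a_{n+3}a_{n+2}^2\big)\Big].\end{aligned}\tag{15}$$
*The coefficients are real, $\tau\ne0$, and $|\kappa_0|,|\kappa_0'|\ge1$. Moreover, uniformly as $m\to\infty$,*
$$|\tau|+\sum_{l\ne0}2^{|l|}(|\kappa_l|+|\kappa_l'|)\to0.\tag{16}$$

*Proof.* **Step 1: the resonances.** Suppose $\Lambda^i+\Lambda^j=\Lambda^k+\Lambda^l$ with different pairs of indices, and let $k$ be the largest index. Since $\Lambda^{k-1}+\Lambda^{k-2}=\Lambda^k$, necessarily $i=j=k-1$ and $l=k-3$.

This gives (15), except that the last three monomials have undetermined real coefficients $\tau_0,\tau_1,\tau_2$. With $Q_n=a_{n+1}\bar a_n^2a_{n-2}$, we obtain
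$$\partial_{X^{(3)}}|a_n|^2=2\Lambda^n\operatorname{Im}(-\tau_0Q_{n-1}+\tau_1Q_n-\tau_2Q_{n+2}).\tag{17}$$

**Step 2: the ratios.** In mean-zero directions, $w^n\Psi_n$ is the derivative with respect to $\xi_n$ of
$$H=\sum_n\alpha^{2n}\Big[H_0(\xi_n,s_n)-\sum_{l>0,\,k\ne0}\frac{\alpha^l\rho^{|k|l}}{2|k|(4-k^2)}\langle R_n^{2-|k|}e^{ik\theta}\rangle\langle R_{n+l}^{2+|k|}e^{-ik\theta}\rangle\Big].$$
Here $H_0$ is the primitive of $\Psi^{(0)}$ given by the logarithmic self-energy and the two radial potentials. Each term of $H$ is rotation invariant.

By (12), $\partial_X$ therefore annihilates $H(\Phi)$ and $\sum w^n\langle\Phi_n^2\rangle$ through degree $M$. These are identities between coefficients, and each coefficient is an absolutely convergent sum. Apart from terms in $s$, the quadratic parts of the two series are
$$\frac\nu m\sum\alpha^{2n}|a_n|^2\qquad\text{and}\qquad 2\sum w^n|a_n|^2.$$

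The derivative $\partial_X$ preserves frequencies, and $\partial_0$ kills resonant monomials. Taking resonant parts in degree four thus shows that $\partial_{X^{(3)}}$ annihilates both quadratic forms. By (17),
$$-\tau_0z+\tau_1-\tau_2z^{-2}=0\qquad\text{for }z=\alpha^2\text{ and }z=\Lambda\alpha^2.$$
Hence $(\tau_0,\tau_1,\tau_2)=\tau(1,2\alpha^2,\alpha^6)$.

**Step 3: weak coupling.** In Steps 3 and 4, constants are independent of $m$. Keep $\alpha,G,G'$ fixed and treat $q=\rho^m$ as an independent complex variable. For $|q|\le q_0$, with $q_0$ small, we have $\nu_k=\ell_k+O(1/m)$ for $k=m,2m$.

The only divisors needed to compute $X^{(3)}$ are
$$\nu(\Lambda^i+\Lambda^j)-\nu_{2m}\Lambda^n=\nu(\Lambda^i+\Lambda^j-2\Lambda^n)-\big(\tfrac12+O(1/m)\big)\Lambda^n.$$
The number $2$ is isolated in $\{\Lambda^i+\Lambda^j:i,j\in\mathbb Z\}$. These divisors therefore have modulus at least $\Lambda^n/4$ for large $m$.

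By (4), and the proof of Lemma 1 with $\sigma=0$, the Taylor coefficients involved grow at most polynomially in $m$. So the coefficients in (15) are holomorphic on $|q|\le q_0$, and their sum with weights $2^{|l|}$ is at most $Cm^C$. At $q=0$ the contours decouple. The Schwarz lemma now gives (16).

At $q=0$, the frequency of mode $m$ about the circle $\xi=s$ is
$$\frac{m-1}2+\frac{m\Lambda}2+\frac m2\,\frac{G+2G's}{1+2s}.$$
Thus $\kappa_0'=m(G'-G)+O(m^Cq)$, which is large.

For $s=0$, the quadratic part of $\Psi^{(0)}$ is $-G\xi^2/2$ plus a term independent of $G$. Its cubic part is affine in $G$. Since $2\ell_m-\ell_{2m}=-1/2$, a term $\mathsf f\,e^{2im\theta}$ of frequency $2\nu$ in $\Psi_0$ produces the response
$$-4m\,\mathsf f\,e^{2im\theta}\quad\text{in }\Phi_0.\tag{18}$$
For the monomial $a_0^2$, the response is $2mG$ plus a constant. Its interaction with $\bar a_0$ shows that, at $q=0$, $\kappa_0$ is a quadratic polynomial in $G$ with leading coefficient $-2m^2$.

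**Step 4: $\tau\ne0$.** Let $\mathsf g_l$ be the coefficient of $z^l$ in $g_m$. For fixed $l\ne0$, the definition of $g_m$ gives
$$\mathsf g_l=-\frac{\alpha^lq^{|l|}}{2\ell_m(\Lambda^l-1)}\big(1+O(1/m)\big).$$

We compute $\tau_1$, the coefficient of $a_1\bar a_0a_{-2}$ in $iX_0$. Each contribution in the recursion is a tree with leaves at levels $1,0,-2$ and root at level $0$. Every passage from level $i$ to level $j$ carries a factor $q^{|i-j|}$ or a higher power. Hence $\tau_1$ vanishes to order at least three in $q$. At order $q^3$, each of the three gaps is crossed exactly once, so all nonlinear interactions occur on contour $0$.

To this order, contour $0$ carries the displacement $(a_0+\mathsf g_1a_1+\mathsf g_{-2}a_{-2})e^{im\theta}+\text{c.c.}$ in the external potential
$$\frac\nu{m\Lambda}\big(\mathsf g_1a_1R_0^{-m}-\mathsf g_{-2}a_{-2}R_0^{m}\big)e^{im\theta}+\text{c.c.}$$
The powers of $R_0$ come from (4). The amplitudes are fixed by the linear equation on contour $0$, since $\Lambda-1=1-\Lambda^{-2}=1/\Lambda$.

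The coefficient of $a_1a_{-2}e^{2im\theta}$ in the quadratic forcing is therefore
$$-\big(G+2\nu/\Lambda+c_m\big)\mathsf g_1\mathsf g_{-2},$$
with $c_m$ independent of $G$. Apply (18) and let the response interact with $\bar a_0$. The other two pairings have wave number zero and produce no response. After division by $\mathsf g_1\mathsf g_{-2}$, the direct cubic terms are affine in $G$. Since $2\ell_m=mG+\text{const}$, Cauchy's estimate in $q$ yields
$$\tau_1=\mathsf g_1\mathsf g_{-2}\big(\mathcal P_m(G)+O(m^Cq)\big),$$
where $\mathcal P_m$ is a quadratic polynomial with leading coefficient $-4m^2(1+m/\Lambda)$.

This polynomial and the one in Step 3 both have modulus at least $2$ outside a set of $G$ of measure $O(1/m)$. Since $dG/d\rho$ is bounded below on $I$, the lemma follows. ∎

Fix $m$ and $\rho$ so that Lemmas 2–5 hold.

## 6. A hyperbolic state of constant flux

Set $a_n=0$ for $n<0$. For $n\ge0$ write
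$$a_n=\epsilon_n\exp(x_n+i\phi_n-i\nu\Lambda^nt),$$
$$\phi_{n+1}-2\phi_n+\phi_{n-2}=\Theta_*+\Theta_n,\qquad \Theta_n=\epsilon_n+\sum_{j=0}^n\gamma^{n-j}y_j.\tag{19}$$
Sequences are extended by zero to negative levels. Choose $\Theta_*\in\{0,\pi\}$ so that $\varsigma=e^{i\Theta_*}$ satisfies $\varsigma\tau\kappa_0>0$. The variables $\phi_0$ and $v=(x,y)$ determine $a$.

Put
$$|v|_z=\sup_{n\ge0}z^{-n}|v_n|,\qquad \mathcal V=\{|v|_{\gamma^2}\le\epsilon^{3/2}\},\qquad\mu=\Lambda\gamma^2,\qquad D_\mu=\operatorname{diag}(\mu^n).$$
For small $\epsilon$, uniformly on $\mathcal V$,
$$\Theta_n/\epsilon_n\longrightarrow\Theta_\infty:=1+\sum_{j\ge0}y_j/\epsilon_j\in[\tfrac12,\tfrac32].\tag{20}$$

**Lemma 6.** *For a suitable $c_*$ and all small $\epsilon$, there are a map $\mathcal N$ on $\mathcal V$ and a linear operator $\mathsf P$, with $\mathsf P$ independent of $\epsilon$, such that:*

(a) *The equations $\dot a_n=X_n+f_n$, $n\ge0$, are equivalent to*
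$$\dot\phi_0=F_*,\qquad \dot v=\epsilon^2D_\mu\mathcal N(v)+F.$$
*Here $F_*$ and $F$ are functions of $(t,\phi_0,v,f)$ with $|F_*|+|F|_{1/\gamma}\le C_\epsilon(1+\sup|f_n|)$.*

(b) *For both $z=\gamma^2$ and $z=1/\gamma$, the operator $\mathsf P$ is invertible in $|\cdot|_z$, and $\mathcal N'=\mathsf P+O(\epsilon)$. The map $\mathcal N$ is injective, and its image contains $\{|\cdot|_{\gamma^2}\le\epsilon^2\}$.*

(c) *$\sup_{n\ge0}|X_n+i\nu\Lambda^na_n|\le C\big(1+|\epsilon^2D_\mu\mathcal N(v)|_{1/\gamma}\big)$.*

(d) *For small $T$, there is a linear operator $\mathcal S$ such that $\zeta=\mathcal SF$ solves $\dot\zeta=\epsilon^2D_\mu(\mathsf P\zeta+F)$ on $[0,T]$, with*
$$|\zeta_n|\le C\min(1,T\mu^n)\,\gamma^{-n}\sup_t|F|_{1/\gamma}.$$

*Proof.* Write $X_n/a_n+i\nu\Lambda^n=A_n+iB_n$. Each monomial of $X_n/a_n$ has argument $\sum n_j\phi_j$, where the integer polynomial $\sum n_jz^j$ vanishes at $1$ and at $\Lambda$. It is therefore divisible by $z^3-2z^2+1$. So the argument is an integer combination of the angles $\Theta_*+\Theta_j$, with coefficients $O(\Lambda^{\rm diam})$. In particular, $A$ and $B$ depend only on $(x,\Theta)$.

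Expand (15) at $x=\Theta=0$. The constant term in $A$ vanishes. By Lemma 5, $\sum_l\kappa_l'\gamma^{2l}\ne0$, so we can choose $c_*$, independently of $\epsilon$, to cancel the constant term in $B$.

Since $\alpha^2\gamma^4=1/(\Lambda\gamma)$, the linear term in $A_n$ is
$$\epsilon^2\mu^n\varsigma\tau\gamma^{-5}\big(-\Theta_{n-1}+2(\Lambda\gamma)^{-1}\Theta_n-(\Lambda\gamma)^{-3}\Theta_{n+2}\big).$$
This vanishes for $\Theta_n=\epsilon_n$. Using $y_n=\Theta_n-\gamma\Theta_{n-1}$ for $n\ge1$, we obtain
$$\begin{aligned}A_n&=\epsilon^2\mu^n\big((P_1(S)y)_n+\tilde A_n\big)+O(\delta_n),\\ B_n&=\epsilon^2\mu^n\big((K(S)x)_n+\tilde B_n\big)+O(\delta_n),\end{aligned}$$
where
$$P_1(z)=\varsigma\tau\gamma^{-6}\Big(1-\frac z{\Lambda\gamma}\Big)\Big(1+\frac z{\Lambda^2\gamma}\Big).$$
By (16), $K(z)$ is $-2\kappa_0$ plus a Laurent series that is small with weight $2^{|l|}$. The terms $O(\delta_n)$ account for the missing negative levels.

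The remainders $\tilde A,\tilde B$ consist of the quadratic Taylor remainders of (15) and the terms of $X$ of degree at least five. By strong locality they are $O(\epsilon_n^2)$. Their derivatives in $x_j$ or $\Theta_j$ are $O(\epsilon_n\Lambda^{-5|n-j|})$.

For $n\ge1$ we have $\dot y_n=(W(S)\dot\phi)_n$, where
$$W(z)=(1-\gamma/z)(z-2+z^{-2})=(z-\Lambda)\Big(1-\frac1z\Big)\Big(1+\frac1{\Lambda z}\Big)\Big(1-\frac\gamma z\Big).$$
Also $\dot y_0=\dot\phi_1-2\dot\phi_0$. Put $P_2(z)=W(\mu z)K(z)$. Let $\mathsf P$ be the compression to $n\ge0$ of $(x,y)\mapsto(P_1(S)y,P_2(S)x)$, and set
$$\mathcal N(v)=\mathsf Pv+(\tilde A,W(\mu S)\tilde B).$$
Putting the boundary terms and the terms $f_n/a_n$ into $F$ proves (a).

On the annulus $\gamma^2\le|z|\le1/\gamma$ we have $1<|\mu z|<\Lambda$. The factorizations above therefore give absolutely convergent real expansions
$$P_i(z)=\bar P_i\exp\sum_{l\ne0}\pi_{i,l}z^l.$$
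The constants $\bar P_1,\bar P_2$ have the signs of $\varsigma\tau$ and $\kappa_0$, so $\bar P_1\bar P_2>0$. Wiener–Hopf factorization shows that $\mathsf P$ is invertible in both norms.

A variation of $y$ of size $\gamma^{2n}$ changes $\Theta_n$ by $O(\gamma^n)$. A variation of size $\gamma^{-n}$ changes it by $O(\gamma^{-n})$. Hence $\mathcal N'-\mathsf P=O(\epsilon)$ in both norms. Since $|\mathcal N(v)-\mathsf Pv|_{\gamma^2}\le C\epsilon^2$, the contraction principle proves (b).

For (c), let $Z=1+|\epsilon^2D_\mu\mathcal N(v)|_{1/\gamma}$. Then $A_n$ and $(W(S)B)_n$ are $O(Z\gamma^{-n})$. Inverting the three lower triangular factors of $W$ gives $B_{n+1}-\Lambda B_n=O(Z\gamma^{-n})$. We also know that $B_n=O(\mu^n)=o(\Lambda^n)$. Summing this recurrence from infinity gives $B_n=O(Z\gamma^{-n})$. Multiplication by $|a_n|$ proves (c).

For (d), first work on all of $\mathbb Z$. Define
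$$e_1(z)=\exp\sum_{l\ne0}\frac{\mu^l\pi_{1,l}+\pi_{2,l}}{\mu^{2l}-1}z^l,\qquad e_2(z)=\exp\sum_{l\ne0}\frac{\mu^l\pi_{2,l}+\pi_{1,l}}{\mu^{2l}-1}z^l.$$
The operators $e_i(S)^{\pm1}$ are bounded for the weights $\gamma^{-n}$ and $(\mu/\gamma)^n$. Moreover,
$$P_1(z)e_2(z)=\bar P_1e_1(\mu z),\qquad P_2(z)e_1(z)=\bar P_2e_2(\mu z).$$
The substitution $\zeta^i=e_i(S)\tilde\zeta^i$ therefore decouples the levels:
$$\frac{d}{dt}\tilde\zeta_n=\epsilon^2\mu^n\left[\begin{pmatrix}0&\bar P_1\\\bar P_2&0\end{pmatrix}\tilde\zeta_n+\tilde F_n\right],\qquad\tilde F^i=e_i(\mu S)^{-1}F^i.$$
The matrix has real eigenvalues of opposite signs. Integrate the stable component forward from $0$ and the unstable component backward from $T$, both with zero data. This gives the stated bound on $\mathbb Z$.

Restricting to $n\ge0$ creates an additional source from the negative levels. By the same bound, its norm is $O(T)\sup_t|F|_{1/\gamma}$. A Neumann series removes it. ∎

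## 7. The exact solution

We solve (7) with the ansatz
$$\xi_n\circ\varphi_n=\Phi_n\circ\varphi_n+\frac{h_n}{\varphi_n'},\qquad h=Ub.\tag{21}$$
Here $\Phi,\beta,U$ are evaluated at $a(t)$. The function $b$ is real, has only passive modes, and vanishes at negative levels. The ansatz preserves $\langle\xi_n\rangle=s_n$.

Let $\mathcal C$ be the convex set of coordinatewise continuous paths $(\phi_0,\zeta,b)$ on $[0,T]$ satisfying
$$|\phi_0|\le1,\qquad |\zeta_n|\le C_1\min(1,T\mu^n)\gamma^{-n},\qquad\|b\|_{Y^1}\le\sqrt T.$$
The constant $C_1$ is chosen after $\epsilon$ and before $T$. For small $T$,
$$\epsilon^{-2}\mu^{-n}|\zeta_n|\le\epsilon^{-2}C_1\sqrt T\,\mu^{-n/2}\gamma^{-n}\le\epsilon^2\gamma^{2n}.$$
Lemma 6(b) therefore defines $v\in\mathcal V$ by $\epsilon^2D_\mu\mathcal N(v)=\zeta$. This determines $a$, and (11) holds.

### Reduction of the equation

Write
$$\dot a=X+f,\qquad \dot b=i\lambda b+\tilde f,\qquad e=X+i\nu Da+f.$$
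For $n<0$ this forces $f_n=-X_n$, which is bounded. We now find the values of $f_n,\tilde f_n$, $n\ge0$, for which (7) holds.

Compose (7) with $\varphi_n$ and multiply by $\varphi_n'$. By (5), the result is
$$\varphi'\,(\partial_t\Phi+\partial_\theta\Psi(\Phi))\circ\varphi+\partial_th+\partial_\theta\Big(\frac{V(\Phi)\circ\varphi-\partial_t\beta}{\varphi'}h+\mathcal Kh\Big)+\mathcal Q+\partial_\theta(\mathcal R\circ\varphi)=0.$$
The Taylor remainder $\mathcal Q$ is quadratic in $h$. By Lemma 1(a) and (1), $\|\mathcal Q\|_{Y^0}\le C\|h\|_{Y^1}^2$.

Now use (12), (13) and Lemma 1(b). At levels $n\ge0$, the equation becomes
$$\varphi'\,(\partial_f\Phi)\circ\varphi+U\tilde f+(\partial_eU)b-\partial_\theta\Big(\frac{\partial_e\beta}{\varphi'}h\Big)=\mathcal E(t,a,b),\qquad\|\mathcal E\|_{Y^0}\le C.\tag{22}$$
All terms have zero mean.

Identify $f_n$ with $2\operatorname{Re}(f_ne^{im\theta})$, so that $(f,\tilde f)$ is a general mean-zero sequence. The operator acting on it in (22) is the compression of $\mathcal G$, plus an operator of norm $O(\epsilon+\sqrt T)$ on $Y^0$. It is therefore invertible.

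The prescribed $f_n$, $n<0$, contribute $O(1)$ in $Y^0$, by strong locality. By Lemma 6(c), the remaining terms on the left contribute $O(\sqrt T(1+C_1))$. Once $\sqrt T(1+C_1)\le1$, equation (22) thus determines $(f,\tilde f)$ as a function of the current state, with
$$\|(f,\tilde f)\|_{Y^0}\le C_0.\tag{23}$$
The constant $C_0$ is independent of $C_1$ and $T$.

### The fixed point

With these $f,\tilde f$, and with $F_*,F$ from Lemma 6(a), define
$$\phi_0^{\rm new}(t)=\int_0^tF_*,\qquad\zeta^{\rm new}=\mathcal S\big[(\mathcal N'(v)-\mathsf P)\zeta+\mathcal N'(v)F\big],$$
$$b^{\rm new}_{n,k}(t)=\int_0^t\exp\Big(i\int_{t'}^t\lambda_{n,k}\Big)\tilde f_{n,k}(t')\,dt'.$$

Since $\lambda$ is real, the decrease of $\sigma$ gains a factor $2T/|k|$. Thus $\|b^{\rm new}\|_{Y^1}\le3TC_0$. The argument of $\mathcal S$ has norm at most $C\epsilon C_1+C_\epsilon$. Choose $\epsilon$ small, then $C_1$ large, then $T$ small. The map then sends $\mathcal C$ into itself.

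Give $\mathcal C$ the topology of uniform convergence of each scalar coordinate. It is a closed convex subset of a Fréchet space. Each coordinate of the image is uniformly bounded and uniformly Lipschitz in time, so the image is relatively compact.

The map is also continuous. Since $\sigma\ge1/2$, convergence in $\mathcal C$ implies convergence of each $b_n$ in the norm $\|\cdot\|_1$ with $\sigma$ replaced by $0$. Lemma 1 holds in that norm too. All sums over levels, and all Neumann series, are uniformly dominated. Finally, $\mathcal N$ is a continuous injection on $\mathcal V$, which is compact in the product topology, so its inverse is continuous.

The Schauder–Tychonoff theorem gives a fixed point. There $\dot b=i\lambda b+\tilde f$, $\dot\phi_0=F_*$, and
$$\frac d{dt}\mathcal N(v)=\mathcal N'(v)(\zeta+F).$$
By Lemma 6(b), the difference quotients of $v$ are bounded in $|\cdot|_{1/\gamma}$. Any coordinatewise limit $v'$ of them satisfies $\mathcal N'(v)v'=\mathcal N'(v)(\zeta+F)$. Since $\mathcal N'(v)$ is injective, $\dot v=\zeta+F$.

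Lemma 6(a) now gives $\dot a=X+f$. Hence (21) solves (7), and undoing the rotation gives a solution of (3). It satisfies
$$v(t)\in\mathcal V,\qquad \|h_n\|_1\le C\delta_n,\qquad\sup_{n,t}|\dot a_n+i\nu\Lambda^na_n|<\infty.\tag{24}$$

The series (2) converges in $C_tL^p$, because $\Lambda\rho^{2/p}<1$. Thus $u\in C_tW^{1,p}\subset C_tL^{p'}\cap C_tL^3$, since $p>4/3$.

Each patch satisfies $\partial_t1_{\Sigma_n}+\operatorname{div}(u1_{\Sigma_n})=0$, and summing gives the vorticity equation. A bounded function of $\omega$ is a constant plus a combination of the $1_{\Sigma_n}$ with bounded coefficients, so it is transported too. This proves assertion 3.

Finally, $\partial_tu+\operatorname{div}(u\otimes u)$ has zero curl and zero mean. So $u$ is a weak Euler solution, with pressure $P\in C_tL^{3/2}$.

## 8. The energy flux

All parameters are now fixed. Let $\xi^N$ be obtained from $\xi$ by replacing $\xi_n$ with $s_n$ for every $n\ge N$. Let $E_N$ be the kinetic energy of the corresponding configuration. The vorticities converge in $C_tL^p$, so $E_N\to E$ uniformly.

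From $\delta E=-\int\psi\,\delta\omega$ and (3),
$$E_N'=2\pi\sum_{0\le n<N}w^n\Big\langle\Psi_n^{\mathbb T}(\xi^N)\,\partial_\theta\big[\Psi_n^{\mathbb T}(\xi)-\Psi_n^{\mathbb T}(\xi^N)\big]\Big\rangle.\tag{25}$$
Define the corresponding model flux by
$$\Pi_N(a)=\sum_{n<N}w^n\Big\langle\Psi_n(\Phi^N)\,\partial_\theta\big[\Psi_n(\Phi)-\Psi_n(\Phi^N)\big]\Big\rangle.$$

**Step 1: $E_N'-2\pi\Pi_N(a)\to0$ uniformly.** The integrals are invariant under rotation and reparametrization, so we compare them using $\varphi_n$. By Lemma 1 and (24), the first factor in (25) is $O(\Lambda^n)$ modulo constants, and it differs from its model by $O(1)$.

The second factor of the model is $O(\Lambda^{n-2(N-n)})$. The second factor in (25) differs from it by $O(\Lambda^{-2(N-n)})+o(1)$. Here the $o(1)$ comes from the periodic Green function and is uniform in $n$.

Since $w\Lambda=\alpha^2<1$, the total error at levels $n\ge0$ is at most
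$$C\sum_{0\le n<N}\alpha^{2n}\big(\Lambda^{-2(N-n)}+o(1)\big)\to0.$$
The negative levels contribute $O(\Lambda^{-2N})$.

**Step 2: only resonant terms of degree at most four matter.** Since $w\Lambda^2=\gamma^{-5}$, the Taylor series of $\gamma^{5N}\Pi_N$ is strongly local at $N$. By (R), the part of $\Pi_N$ of degree greater than $M$ is $O(\gamma^{-5N}\epsilon_N^M)$, which tends to zero.

By Lemma 2(a), the nonresonant terms of degree at most $M$ equal $\partial_0Z_N$, where $\alpha^{-2N}Z_N$ is strongly local. By (24),
$$\partial_0Z_N=\frac d{dt}Z_N(a(t))+O(\alpha^{2N}).$$
Their time integrals therefore tend to zero.

Rotation invariance allows only even degrees. The resonant terms of degree at least six are $O(\gamma^{-5N}\epsilon_N^6)$, which also tends to zero.

**Step 3: the remaining terms.** By (12), $\Pi_N=-\partial_XH(\Phi^N)$ through degree $M$. Apart from terms in $s$, the resonant quadratic part of $H(\Phi^N)$ is
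$$\frac\nu m\sum_j\chi_{j-N}\,\alpha^{2j}|a_j|^2.$$
By the decay of the coefficients of $g_m$, we have $\chi_l\to1$ as $l\to-\infty$ and $\chi_l\to0$ as $l\to+\infty$, both exponentially fast. As in Step 2 of Lemma 5, the remaining part of $\Pi_N$ is $-\partial_{X^{(3)}}$ applied to this quadratic form.

Put $J_n=\gamma^{-5(n+1)}\operatorname{Im}Q_n$. Formula (17) becomes
$$\alpha^{2n}\partial_{X^{(3)}}|a_n|^2=2\tau\big(-J_{n-1}+2\Lambda^{-1}J_n-\Lambda^{-3}J_{n+2}\big).$$
Since $2\Lambda^{-1}=1+\Lambda^{-3}$, the remaining part of $\Pi_N$ equals
$$-\frac{2\nu\tau}m\sum_lJ_{N+l}\big[(\chi_l-\chi_{l+1})+\Lambda^{-3}(\chi_l-\chi_{l-2})\big].$$
The brackets are absolutely summable, and their sum is $1-2\Lambda^{-3}>0$. By (19) and (20), the $J_n$ are bounded and converge uniformly in time to $\varsigma\gamma^{-6}\epsilon^5\Theta_\infty(t)$.

Integrating (25) and letting $N\to\infty$, we conclude that
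$$E'(t)=-\frac{4\pi\nu\varsigma\tau}{m\gamma^6}\,(1-2\Lambda^{-3})\,\epsilon^5\,\Theta_\infty(t).$$
The function $\Theta_\infty$ is continuous and at least $1/2$, and $\tau\ne0$. So $E'$ is continuous and never vanishes.

If $E'$ is positive, replace $u(x,t)$ by $-u(x,T-t)$. Then rescale to $Tu(x,Tt)$, which is defined on $[0,1]$. This proves assertion 1.

**Step 4: the local balance.** Away from the origin, $\omega$ is locally bounded. Hence $u$ is locally $C^\beta$ in space for every $\beta<1$, uniformly in time. By the Duchon–Robert formula [DR2], the local energy identity holds wherever $u$ has this regularity for some $\beta>1/3$. The left side of assertion 2 is therefore a distribution $\mathcal D$ supported on $\{x=0\}$.

Suppose a test function vanishes at $x=0$ for all times. Its product with a cutoff to $B_r(0)$ has first derivatives bounded uniformly in $r$. Since $|u|^2$ and $(|u|^2/2+P)u$ are integrable, letting $r\to0$ shows that $\mathcal D$ annihilates the test function. On test functions independent of $x$, $\mathcal D$ acts as $E'$. Hence $\mathcal D=E'(t)\delta_{x=0}$, and the theorem is proved. ∎
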